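\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\renewcommand{\themaincorollary}{\Alph{maincorollary}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title{Sobolev conjugacies, invariant densities and rigidity for $C^1$ Anosov actions on nilmanifolds}
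\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much of the rigidity of Anosov actions of higher rank lattices on nilmanifolds remains in class $C^1$. The conjugacy to the affine model and its inverse lie in $W^{1,p}$ for every finite $p$, and this fails for $p=\infty$. For lattices in simple groups, the volume preserving actions with a given model are all $C^1$ conjugate to it if and only if the associated representation of the ambient group is absolutely irreducible. The results also apply to Zariski dense subgroups of $\SL(d,\Z)$. The main tool is an elliptic regularity theorem for maps that respect plaques tangent to merely continuous distributions.
\end{abstract}

\tableofcontents

\section{Introduction}

The rigidity of Anosov actions of higher rank lattices is a central part of the Zimmer program. It was developed by Hurder \cite{Hu}, Katok--Lewis--Zimmer \cite{KLZ}, Katok--Spatzier \cite{KS}, Margulis--Qian \cite{MQ} and others. On tori and nilmanifolds, Brown--Rodriguez Hertz--Wang \cite{BRW} proved a global theorem under a mild lifting hypothesis; see \cite{Lee,LM} for later work. Their theorem has two halves. The first produces a topological conjugacy to an affine action, and it is valid for $C^1$ actions. The second shows that the conjugacy is a diffeomorphism, and it is proved for $C^\infty$ actions. This paper is about the second half in class $C^1$.

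The usual tools for differentiating a conjugacy are Liv\v sic theory, normal forms, Journ\'e's lemma \cite{J} and absolute continuity of foliations. All of them need more than continuity of the derivative, and for a single map the loss is real. Robinson--Young \cite{RY} found a $C^1$ Anosov diffeomorphism whose foliations are not absolutely continuous, and by Avila--Bochi \cite{AB} a generic $C^1$ map has no absolutely continuous invariant probability. More regularity is also assumed in the rigidity theorems for other groups: those of Cawley \cite{Caw} for $\SL(2,\Z)$, of Gorodnik--Hitchman--Spatzier \cite{GHS} for perturbations of actions of Zariski dense groups, and of Rodriguez Hertz--Wang \cite{RW} for abelian groups. This leaves the $C^1$ counterpart of the smooth rigidity problem of \cite[\S1.1]{BRW}:
\begin{center}
\emph{If an Anosov action of a higher rank lattice is only $C^1$,\\ is its conjugacy to the affine model still differentiable?}
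\end{center}

We obtain the following answers.
\begin{itemize}
\item[\bf (I)] Sobolev rigidity (Theorem \ref{A} and Corollary \ref{CA}). The conjugacy and its inverse belong to $W^{1,p}$ for all $p<\infty$.
\item[\bf (II)] Invariant densities (Theorem \ref{A}). The action preserves an ergodic probability equivalent to volume, and every element satisfies Pesin's entropy formula.
\item[\bf (III)] $C^1$ rigidity (Theorem \ref{B}). For absolutely irreducible representations of simple groups, the conjugacy is a $C^1$ diffeomorphism exactly when a continuous volume is preserved.
\item[\bf (IV)] Sharpness (Theorem \ref{C} and Corollary \ref{CB}). Bi-Lipschitz rigidity fails for every affine model. Without absolute irreducibility, $C^1$ rigidity fails even for small volume preserving perturbations.
\end{itemize}

The positive results come from a regularity criterion, Theorem \ref{criterion}. The conjugacy respects the stable and unstable manifolds of all conjugates of one Anosov element. Formally, this is an overdetermined elliptic system of first order. Its coefficients are only continuous and the foliations are not known to be absolutely continuous, so it has no evident meaning in the sense of distributions. We replace it by an inequality between oscillations at different scales, which can be iterated in $L^p$.

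Several ideas used here have earlier forms. Translates of invariant foliations are combined with elliptic regularity in \cite{FM,GHS}. There, smoothness along the leaves is proved first by dynamical arguments, whereas our criterion assumes no differentiability along leaves. Freezing the coefficients of an elliptic operator is classical, and our iteration is in the spirit of Caffarelli's perturbation method \cite{Caf}. Translates of the Anosov splitting are used to make a measurable framing continuous in \cite{KLZ,MQ}; see also \cite{FL}. In Section \ref{sec:C1} we do this with the weak derivative of the conjugacy in place of the framing given by cocycle superrigidity. The examples use the successive conjugations of Anosov--Katok \cite{AK}.

\section{Statement of main results}

Let $M=N/\Lambda$ be a compact nilmanifold of dimension $d$, with $N$ connected and simply connected. Let $\fn$ be the Lie algebra of $N$, with a fixed inner product, and let $m$ be the Haar probability on $M$. The charts $u\mapsto\exp(u)x$ identify each $T_xM$ with $\fn$, and they send a fixed multiple of Lebesgue measure to $m$. A \emph{continuous volume} is a probability $\phi\,m$ with $\phi$ continuous and positive.

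An \emph{affine map} of $M$ is an automorphism followed by a left translation. An affine action $\rho$ of a group $\Gamma$ has constant derivative. This defines its \emph{linear part} $L:\Gamma\to\GL(\fn)$, which satisfies $|\det L|=1$ and
\begin{equation}\label{chart}
\rho(\gamma)(\exp(u)x)=\exp(L(\gamma)u)\,\rho(\gamma)x .
\end{equation}
An action $\alpha:\Gamma\to\mathrm{Diff}^1(M)$ is \emph{Anosov} if $\alpha(\gamma_0)$ is an Anosov diffeomorphism for some $\gamma_0\in\Gamma$. It is \emph{modelled on $\rho$} if there is a homeomorphism $h$ of $M$, called the \emph{conjugacy}, such that
\begin{equation}\label{conj}
h\circ\alpha(\gamma)=\rho(\gamma)\circ h,\qquad \forall\gamma\in\Gamma .
\end{equation}

\subsection{Sobolev rigidity and invariant densities}

Call $L$ \emph{balanced} if, whenever a finite index subgroup $\Gamma'$ preserves a subspace $W\subset\fn$, one has $|\det (L(\gamma)|_W)|=1$ for all $\gamma\in\Gamma'$. This is automatic if every finite index subgroup of $\Gamma$ has finite abelianization, for instance if $\Gamma$ has property (T). It also holds if the Zariski closure of $L(\Gamma)$ has semisimple Lie algebra, since a connected semisimple group has no nontrivial character.

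\begin{maintheorem}\label{A}
Let $\alpha$ be a $C^1$ Anosov action modelled on an affine action with balanced linear part $L$, and let $h$ be the conjugacy. Then:
\begin{enumerate}[(1)]
\item $h$ and $h^{-1}$ belong to $W^{1,p}$ for every $p<\infty$. In particular they are differentiable almost everywhere and H\"older with every exponent less than $1$.
\item The invariant probability $\mu=(h^{-1})_*m$ is equivalent to $m$, and it is ergodic for every Anosov element. Both $d\mu/dm$ and $dm/d\mu$ belong to $L^p(m)$ for every $p<\infty$.
\item For every $\gamma\in\Gamma$, the Lyapunov exponents of $\alpha(\gamma)$ at $m$-almost every point are the logarithms of the moduli of the eigenvalues of $L(\gamma)$. The entropy of $\alpha(\gamma)$ with respect to $\mu$ is the sum of the positive ones, counted with multiplicity.
\end{enumerate}
\end{maintheorem}

For lattices, the existence of a model is known, and we get a global statement.

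\begin{maincorollary}\label{CA}
Let $\Gamma$ be a lattice in a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least $2$. Let $\alpha$ be a $C^1$ Anosov action of $\Gamma$ on $M$. Assume that $\alpha$ lifts to an action on $N$, or that $\Gamma$ is cocompact, or that $\alpha$ preserves some probability measure. Then $\alpha$ is modelled on an affine action, and all the conclusions of Theorem \ref{A} hold.
\end{maincorollary}

\subsection{$C^1$ rigidity}

A real representation is \emph{absolutely irreducible} if its complexification is irreducible.

\begin{maintheorem}\label{B}
Let $\alpha$ be a $C^1$ Anosov action modelled on an affine action with linear part $L$, and let $h$ be the conjugacy. Assume that the Lie algebra $\fh$ of the Zariski closure of $L(\Gamma)$ in $\GL(\fn)$ is simple and acts absolutely irreducibly. Then:
\begin{enumerate}[(1)]
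\item There is a continuous Riemannian metric on $M$ for which $Dh_x:T_xM\to\fn$ is conformal at almost every $x$.
\item $h$ is a $C^1$ diffeomorphism if and only if the Anosov element $\alpha(\gamma_0)$ preserves a continuous volume.
\end{enumerate}
\end{maintheorem}

This applies, for example, to the linear action on $\T^d$ of any Zariski dense subgroup of $\SL(d,\Z)$, $d\ge2$.

\subsection{Sharpness and classification}

For a finitely generated group, we measure the $C^1$ distance between two actions on a fixed finite symmetric generating set.

\begin{maintheorem}\label{C}
Let $\rho$ be an affine Anosov action of a finitely generated group $\Gamma$. Let $Z\in\End(\fn)$ be nonzero, with
\begin{equation}\label{bounded}
\sup_{\gamma\in\Gamma}\|L(\gamma)ZL(\gamma)^{-1}\|<\infty .
\end{equation}
Then arbitrarily $C^1$ close to $\rho$ there is a $C^1$ Anosov action $\alpha$, modelled on $\rho$, with the following properties:
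\begin{enumerate}[(1)]
\item No $C^1$ diffeomorphism conjugates $\alpha$ to an affine action.
\item If $\tr Z=0$, then $\alpha$ preserves $m$.
\item If $Z$ is the identity, then no bi-Lipschitz homeomorphism conjugates $\alpha$ to an affine action.
\end{enumerate}
\end{maintheorem}

The identity always satisfies \eqref{bounded}, so Theorem \ref{A}(1) does not extend to $p=\infty$.

Now let $G$ be the group of real points of a simply connected, almost $\R$-simple algebraic group of real rank at least $2$, and let $\Gamma<G$ be a lattice. We use Margulis superrigidity in the following form \cite{Mar}, \cite[Chapter 16]{Mo}. On a finite index subgroup, every finite dimensional real representation $L$ of $\Gamma$ can be written as
\begin{equation}\label{super}
L(\gamma)=\pi(\gamma)\,c(\gamma),
\end{equation}
where $\pi$ is a rational representation of $G$, and $c$ is a representation with relatively compact image that commutes with $\pi(G)$.

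\begin{maincorollary}\label{CB}
Let $\rho$ be an affine Anosov action of such a lattice $\Gamma$, and let $\pi$ be given by \eqref{super}. The following are equivalent:
\begin{enumerate}[(1)]
\item Every $C^1$ Anosov action that is modelled on $\rho$ and preserves a continuous volume is $C^1$ conjugate to $\rho$.
\item The same holds for those actions that preserve $m$ and are sufficiently $C^1$ close to $\rho$.
\item $\pi$ is absolutely irreducible.
\end{enumerate}
In particular, for $d\ge3$, every $C^1$ Anosov action of a finite index subgroup of $\SL(d,\Z)$ on $\T^d$ that preserves a continuous volume is $C^1$ conjugate to an affine action.
\end{maincorollary}

When the ambient group has several simple factors, Corollary \ref{CA} and Theorem \ref{C} still apply, but we do not claim the equivalence.

\section{Elliptic regularity along continuous distributions}\label{sec:reg}

There is no dynamics in this section. Let $M$ and $M'$ be closed Riemannian manifolds of dimension $d$.

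\begin{definition}
A \emph{plaque family} tangent to a continuous distribution $E$ on $M$ is a family of embedded $C^1$ disks $\cW(x)$, centered at $x\in M$ and everywhere tangent to $E$, that depend continuously on $x$ in the $C^1$ topology. We write $\cW_\delta(x)$ for the intrinsic ball of radius $\delta$ about $x$ in $\cW(x)$. A map $h:M\to M'$ \emph{carries} $\cW$ into a plaque family $\cW'$ if for every $\varepsilon>0$ there is $\delta>0$ such that $h(\cW_\delta(x))\subset\cW'_\varepsilon(h(x))$ for all $x$.
\end{definition}

\begin{theorem}\label{criterion}
Let $h:M\to M'$ be H\"older continuous. For each $i$ in some index set, suppose that $h$ carries a plaque family tangent to $E_i$ into a plaque family tangent to $F_i$. Assume that at no point $x\in M$ is there a linear map $T:T_xM\to T_{h(x)}M'$ of rank one such that
\begin{equation}\label{respect}
T(E_i(x))\subset F_i(h(x)),\qquad\forall i .
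\end{equation}
Then $h\in W^{1,p}$ for every $p<\infty$.
\end{theorem}

\subsection{An inequality between oscillations}

A \emph{system} is a finite list $(v_j,Q_j)_{1\le j\le q}$ of unit vectors $v_j\in\R^d$ and orthogonal projections $Q_j$ of $\R^d$. It is \emph{elliptic} if for all nonzero $\xi,w\in\R^d$ there is $j$ with $\langle\xi,v_j\rangle Q_jw\ne0$. For a continuous map $u:\R^d\to\R^d$, put
\[
\omega_ru(x)=\diam u\big(\overline B(x,r)\big).
\]

\begin{proposition}\label{osc}
Fix an elliptic system, $\beta\in(0,1]$ and $d/\beta<p<\infty$. There is $\eta\in(0,1)$ with the following property. Let $u:\R^d\to\R^d$ be $\beta$-H\"older with compact support. Suppose that there are $K,t_0>0$ such that
\begin{equation}\label{hyp}
|Q_j(u(x+tv_j)-u(x))|\le \eta\,\omega_{2t}u(x)+\omega_{\eta t}u(x+tv_j)+Kt
\end{equation}
for all $x\in\R^d$, $1\le j\le q$ and $0<t\le t_0$. Then $u\in W^{1,p}$.
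\end{proposition}

For the proof we need the classical estimate with constant coefficients.

\begin{lemma}\label{CZ}
For an elliptic system and $1<p<\infty$ there is $C$ such that
\[
\|D\varphi\|_p\le C\sum_j\|Q_j\partial_{v_j}\varphi\|_p,\qquad\forall\varphi\in C_c^\infty(\R^d,\R^d).
\]
\end{lemma}

\begin{proof}
By ellipticity, $A(\xi)=\sum_j\langle\xi,v_j\rangle^2Q_j$ is positive definite for $\xi\neq0$. The Fourier transform of $\varphi$ satisfies
\[
\xi_k\widehat\varphi(\xi)=\sum_j\big[\xi_k\langle\xi,v_j\rangle A(\xi)^{-1}\big]\,\langle\xi,v_j\rangle Q_j\widehat\varphi(\xi).
\]
The matrices in brackets are homogeneous of degree $0$ and smooth away from the origin. By the Mikhlin multiplier theorem \cite[Chapter IV]{St}, they define bounded operators on $L^p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{osc}]
Constants $C,C_0$ depend only on the system and on $p$. Constants $K_0,K_1$ may also depend on $u$, $K$ and $t_0$. Put
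\[
\Theta(r)=r^{-1}\|\omega_ru\|_p .
\]
Since $\|u(\cdot+z)-u\|_p\le|z|\,\Theta(|z|)$ and $p>1$, it suffices to prove that $\Theta$ is bounded on $(0,t_0]$. At the outset, H\"older continuity and compactness of the support give only
\begin{equation}\label{apriori}
\sup_{0<r\le t_0}r^{1-\beta}\Theta(r)<\infty .
\end{equation}

\paragraph{Step 1.} We estimate the derivative of a smoothing of $u$.

Fix a smooth probability density $\psi$ supported in the unit ball, and let $\psi_t=t^{-d}\psi(\cdot/t)$. Let $\sigma_{j,t}$ be the uniform probability on the segment $[-tv_j,0]$. For $0<t\le t_0$ define
\[
u_t=u*\psi_t*\sigma_{1,t}*\cdots*\sigma_{q,t}\in C_c^\infty .
\]
The kernel is a probability supported in $\overline B(0,bt)$, where $b=q+1$. Hence
\begin{equation}\label{close}
|u-u_t|\le\omega_{bt}u .
\end{equation}
We have $\partial_{v_j}(u*\sigma_{j,t})=t^{-1}(u(\cdot+tv_j)-u)$, and convolution with a probability does not increase $L^p$ norms. Therefore
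\[
\|Q_j\partial_{v_j}u_t\|_p\le t^{-1}\|Q_j(u(\cdot+tv_j)-u)\|_p .
\]
The difference on the right vanishes outside a bounded set independent of $t\le t_0$. Applying \eqref{hyp} on that set, and then Lemma \ref{CZ}, we get
\begin{equation}\label{step1}
\|Du_t\|_p\le C\eta\big(\Theta(2t)+\Theta(\eta t)\big)+K_1 .
\end{equation}

\paragraph{Step 2.} We pass from $u_t$ to the oscillation of $u$ at a scale $r\ge2bt$.

By \eqref{close},
\begin{equation}\label{split}
\omega_ru(x)\le\omega_ru_t(x)+2\sup_{y\in\overline B(x,r)}\omega_{bt}u(y).
\end{equation}
As $p>d$, Morrey's inequality gives $\omega_ru_t(x)^p\le Cr^{p-d}\int_{B(x,r)}|Du_t|^p$. Integration in $x$ yields $\|\omega_ru_t\|_p\le Cr\|Du_t\|_p$.

For the last term of \eqref{split}, note that $\omega_{bt}u(y)\le\omega_{2bt}u(z)$ for every $z\in B(y,bt)$. Averaging over $z$, we find
\[
\sup_{y\in\overline B(x,r)}\omega_{bt}u(y)^p\le Ct^{-d}\int_{B(x,2r)}(\omega_{2bt}u)^p .
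\]
So the $L^p$ norm of that term is at most $C(r/t)^{d/p}\,t\,\Theta(2bt)$. Dividing \eqref{split} by $r$ gives
\begin{equation}\label{step2}
\Theta(r)\le C\|Du_t\|_p+C(t/r)^{1-d/p}\,\Theta(2bt).
\end{equation}

\paragraph{Step 3.} We absorb the smaller scales.

Take $t=\kappa r$ with $0<\kappa\le1/(2b)$. By \eqref{step1} and \eqref{step2}, for all $0<r\le t_0$,
\begin{equation}\label{recursion}
\Theta(r)\le C_0\Big(\eta\,\Theta(2\kappa r)+\eta\,\Theta(\eta\kappa r)+\kappa^{1-d/p}\,\Theta(2b\kappa r)\Big)+K_0 .
\end{equation}
Since $\beta>d/p$, we can choose first $\kappa$ and then $\eta$, independently of $u$, so that
\begin{equation}\label{choice}
C_0\big(2\eta^\beta\kappa^{\beta-1}+\kappa^{\beta-d/p}\big)\le\tfrac12 .
\end{equation}
For $\delta>0$ put
\[
w_\delta(r)=\min\{1,(r/\delta)^{1-\beta}\},\qquad \Theta_\delta=\sup_{0<r\le t_0}w_\delta(r)\Theta(r).
\]
The number $\Theta_\delta$ is finite by \eqref{apriori}. For $0<\lambda\le1$ we have $w_\delta(r)\le\lambda^{\beta-1}w_\delta(\lambda r)$, and hence $w_\delta(r)\Theta(\lambda r)\le\lambda^{\beta-1}\Theta_\delta$. Multiply \eqref{recursion} by $w_\delta(r)$ and use this with $\lambda=2\kappa$, $\eta\kappa$ and $2b\kappa$. By \eqref{choice},
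\[
\Theta_\delta\le\tfrac12\Theta_\delta+K_0 .
\]
Thus $\Theta_\delta\le2K_0$ for every $\delta$. Letting $\delta\to0$ gives $\Theta\le2K_0$ on $(0,t_0]$.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

Let $\beta$ be a H\"older exponent of $h$. Fix $p>d/\beta$ and $x_0\in M$. By compactness, it suffices to prove that $h\in W^{1,p}$ near $x_0$. We work in coordinates around $x_0$ and $h(x_0)$, in which we may assume that $h$ is bounded.

At $x_0$, each condition in \eqref{respect} defines a linear subspace of the space of matrices. So finitely many indices $i$ already exclude all maps of rank one, and we discard the others. For each remaining $i$, pair every vector of an orthonormal basis of $E_i(x_0)$ with the orthogonal projection onto $F_i(h(x_0))^\perp$. This gives a system $(v_j,Q_j)$. It is elliptic, because $\langle\xi,v_j\rangle Q_jw=0$ for all $j$ means that $T=\langle\xi,\cdot\rangle w$ satisfies \eqref{respect}. Let $\eta$ be given by Proposition \ref{osc}.

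We claim that there are a small ball $U$ about $x_0$ and $t_0>0$ such that, for all $x\in U$, all $j$ and $0<t\le t_0$, some point $y$ satisfies
\begin{equation}\label{chord}
|y-x-tv_j|\le\eta t,\qquad |Q_j(h(y)-h(x))|\le\eta\,|h(y)-h(x)| .
\end{equation}
Let $i$ be the index from which $j$ comes, and let $\cW,\cW'$ be the corresponding plaque families. By continuity of $E_i$, for $x$ near $x_0$ the plaque $\cW(x)$ contains a graph of slope at most $\eta$ over a ball of uniform radius about $x$ in $x+E_i(x_0)$. Let $y$ be the point of this graph over $x+tv_j$. Then $y\in\cW_{2t}(x)$, and the first inequality holds. Likewise, for $x$ near $x_0$ and $\varepsilon$ small, $\cW'_\varepsilon(h(x))$ lies in a graph of slope at most $\eta$ over a ball in $h(x)+F_i(h(x_0))$. This graph contains $h(y)$ if $t_0$ is small, which gives the second inequality.

Choose $\chi\in C_c^\infty(U)$ equal to $1$ near $x_0$, and put $u=\chi h$, extended by zero. Decrease $t_0$ so that $2t_0$ is less than the distance from the support of $\chi$ to $\partial U$. If $x\notin U$, the left side of \eqref{hyp} is zero. If $x\in U$, take $y$ as in \eqref{chord}. Then
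\[
u(y)-u(x)=\chi(x)(h(y)-h(x))+(\chi(y)-\chi(x))h(y),
\]
and the last term has norm at most $Kt/2$ for some constant $K$. Hence
\[
|Q_j(u(y)-u(x))|\le\eta\,|u(y)-u(x)|+Kt\le\eta\,\omega_{2t}u(x)+Kt .
\]
Moreover $|u(x+tv_j)-u(y)|\le\omega_{\eta t}u(x+tv_j)$. So \eqref{hyp} holds, and $u\in W^{1,p}$ by Proposition \ref{osc}. \qed

\section{Sobolev conjugacies and invariant densities}\label{sec:sob}

Let $\alpha$ be a $C^1$ Anosov action modelled on $\rho$, with conjugacy $h$ and Anosov element $\alpha(\gamma_0)$. We first check the hypotheses of Theorem \ref{criterion} for $h$ and $h^{-1}$, and then prove Theorem \ref{A} and Corollary \ref{CA}.

\subsection{Translates of the Anosov splitting}\label{translates}

The linear part of an expansive affine map is hyperbolic. Otherwise some nonzero $u\in\fn$ has a bounded full orbit under it, and by \eqref{chart} the orbits of $x$ and $\exp(\varepsilon u)x$ stay close for all time. In particular $L(\gamma_0)$ is hyperbolic. Let $\fn=V^s\oplus V^u$ be its splitting. Both summands are nonzero, since $|\det L(\gamma_0)|=1$.

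For every $\gamma\in\Gamma$, the map $\alpha(\gamma\gamma_0\gamma^{-1})$ is a $C^1$ Anosov diffeomorphism. Denote its continuous splitting by $E^s_\gamma\oplus E^u_\gamma$. The splitting of $\rho(\gamma\gamma_0\gamma^{-1})$ is constant, equal to
\[
V^s_\gamma\oplus V^u_\gamma=L(\gamma)V^s\oplus L(\gamma)V^u .
\]
We use two standard facts about $C^1$ Anosov diffeomorphisms.
\begin{itemize}
\item The local stable manifolds form a plaque family tangent to the stable bundle. They are uniformly contracted, and the plaque through $x$ contains every point whose forward orbit stays close enough to that of $x$ \cite[\S6.4]{KH}. The same holds for unstable manifolds in backward time.
\item A topological conjugacy between two such diffeomorphisms is H\"older, and so is its inverse \cite[Theorem 19.1.2]{KH}.
\end{itemize}
By the first fact, for each $\gamma$ and $\sigma\in\{s,u\}$, the map $h$ carries a plaque family tangent to $E^\sigma_\gamma$ into one tangent to $V^\sigma_\gamma$, and $h^{-1}$ carries the latter into the former.

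\begin{lemma}\label{linear}
Assume that $L$ is balanced.
\begin{enumerate}[(1)]
\item For every nonzero $w\in\fn$ there is $\gamma$ with $w\notin V^s_\gamma\cup V^u_\gamma$.
\item For every nonzero $\xi\in\fn^*$ there is $\gamma$ such that $\xi$ vanishes on neither $V^s_\gamma$ nor $V^u_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $X=\bigcap_\gamma(V^s_\gamma\cup V^u_\gamma)$ is invariant under $L(\Gamma)$. The Zariski topology is Noetherian, so $X$ equals a finite subintersection. It is therefore a finite union of subspaces, and $\Gamma$ permutes the maximal ones. Let $W$ be one of these. It is preserved by a finite index subgroup, which contains $\gamma_0^k$ for some $k\ge1$. Being a subspace contained in $V^s\cup V^u$, it lies in $V^s$ or in $V^u$. If $W\neq0$, then $|\det(L(\gamma_0^k)|_W)|\ne1$, which is impossible as $L$ is balanced. Thus $X=\{0\}$, which is (1).

The dual representation is balanced too, since an invariant subspace of $\fn^*$ is the dual of a quotient of $\fn$ by an invariant subspace. The stable and unstable spaces of $\gamma_0$ in $\fn^*$ are the annihilators of $V^s$ and $V^u$. So (2) is (1) for the dual representation.
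\end{proof}

\subsection{Proof of Theorem \ref{A}}

Let $T=\xi(\cdot)w:T_xM\to\fn$ have rank one, and suppose that $T(E^\sigma_\gamma(x))\subset V^\sigma_\gamma$ for all $\gamma$ and $\sigma$. For each $\gamma$, the covector $\xi$ is nonzero on $E^s_\gamma(x)$ or on $E^u_\gamma(x)$. Hence $w\in V^s_\gamma\cup V^u_\gamma$ for all $\gamma$, contrary to Lemma \ref{linear}(1).

Next let $T=\xi(\cdot)w:\fn\to T_xM$ have rank one, with $T(V^\sigma_\gamma)\subset E^\sigma_\gamma(x)$ for all $\gamma$ and $\sigma$. For $\gamma$ as in Lemma \ref{linear}(2), we get $w\in E^s_\gamma(x)\cap E^u_\gamma(x)=\{0\}$, again a contradiction. So Theorem \ref{criterion} applies to $h$ and to $h^{-1}$, and both lie in $W^{1,p}$ for all $p<\infty$.

A continuous map of class $W^{1,p}$ with $p>d$ is $(1-d/p)$-H\"older. It is differentiable almost everywhere, sends null sets to null sets, and satisfies the area formula; see \cite{HK}. This completes (1). It also shows that $\mu$ is equivalent to $m$, with density $J=|\det Dh|$, and that $(Dh_x)^{-1}=D(h^{-1})_{h(x)}$ almost everywhere. Then $J\in L^p(m)$ for all $p<\infty$, and
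\[
\int J^{-p}\,dm=\int|\det D(h^{-1})|^{p+1}\,dm<\infty .
\]
If $\alpha(\gamma)$ is Anosov, then $\rho(\gamma)$ is a smooth volume preserving Anosov diffeomorphism, hence ergodic for $m$. So $\alpha(\gamma)$ is ergodic for $\mu$. This proves (2).

Differentiating \eqref{conj}, we get for every $\gamma$ and almost every $x$
\begin{equation}\label{cocycle}
Dh_{\alpha(\gamma)x}\,D\alpha(\gamma)_x=L(\gamma)\,Dh_x .
\end{equation}
By (1) and (2), the functions $\log^+\|(Dh_x)^{\pm1}\|$ are $\mu$-integrable. By Birkhoff's theorem they grow sublinearly along almost every orbit of $\alpha(\gamma)$. Applying \eqref{cocycle} to the powers of $\gamma$, we see that $\alpha(\gamma)$ has the Lyapunov exponents of $L(\gamma)$. Finally, $h$ is an isomorphism from $(\alpha(\gamma),\mu)$ to $(\rho(\gamma),m)$, and the entropy of the smooth system $(\rho(\gamma),m)$ is given by Pesin's formula. This proves (3). \qed

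\subsection{Proof of Corollary \ref{CA}}

Here and in Section \ref{sec:examples} we use the following result.

\begin{theorem}[Walters \cite{W}]\label{walters}
A homeomorphism that conjugates two affine maps of a compact nilmanifold with hyperbolic linear parts is affine.
\end{theorem}

Under each of the three assumptions, a finite index subgroup of $\Gamma$ lifts to $N$ \cite[Remark 1.5]{BRW}. The linear data of an Anosov diffeomorphism of $M$ are hyperbolic \cite{Fr,Man}. Now \cite[Theorem 1.3]{BRW}, which concerns $C^0$ actions, gives a finite index subgroup $\Gamma_1$ and a continuous map $h$, homotopic to the identity, that semiconjugates $\alpha|_{\Gamma_1}$ to an action by automorphisms. As $\Gamma_1$ contains a positive power of $\gamma_0$, the Franks--Manning theorem implies that $h$ is a homeomorphism; see \cite[\S8]{BRW}.

We may assume that $\Gamma_1$ is normal. Let $\gamma_1\in\Gamma_1$ be a positive power of $\gamma_0$, and put $\rho(\gamma)=h\alpha(\gamma)h^{-1}$ for all $\gamma\in\Gamma$. The homeomorphism $\rho(\gamma)$ conjugates the hyperbolic automorphisms $\rho(\gamma_1)$ and $\rho(\gamma\gamma_1\gamma^{-1})$. By Theorem \ref{walters} it is affine. Since $\Gamma$ has property (T), the linear part of $\rho$ is balanced, and Theorem \ref{A} applies. \qed

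\section{Continuity of the derivative}\label{sec:C1}

In this section we assume the hypotheses of Theorem \ref{B}. The linear part is balanced, so Theorem \ref{A} and \eqref{cocycle} are available.

\subsection{Continuity up to scalars}

\begin{proposition}\label{scalar}
Near each point of $M$ there is a continuous map $x\mapsto S_x\in\GL(\fn)$, with $|\det S_x|=1$, such that $Dh_x=\lambda(x)S_x$ almost everywhere for a measurable real function $\lambda$. At each point, $S_x$ is determined up to sign.
\end{proposition}

The proof uses an algebraic lemma.

\begin{lemma}\label{algebra}
Let $\cA\subset\End(\fn)$ be a subalgebra containing the identity, with $[\fh,\cA]\subset\cA$. Then $\cA=\R$ or $\cA=\End(\fn)$.
\end{lemma}

\begin{proof}
By absolute irreducibility, only scalars commute with $\fh$. The connected group $H$ generated by $\exp\fh$ acts on $\cA$ by conjugation, and it preserves the radical $\mathcal R$ of $\cA$. Since $\mathcal R$ is nilpotent, $\mathcal R\fn$ is a proper $H$-invariant subspace. Hence $\mathcal R=0$ and $\cA$ is semisimple. The center of $\cA$ is a product of copies of $\R$ and $\mathbb C$, so it has finitely many $\R$-algebra automorphisms. It therefore commutes with $H$ and equals $\R$. Thus $\cA$ is central simple.

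Let $\cB$ be the commutant of $\cA$. By the double centralizer theorem, multiplication is an isomorphism $\cA\otimes\cB\to\End(\fn)$. A central simple algebra has only one trace up to scalars, so
\begin{equation}\label{trace}
\tr(ab)=d^{-1}\tr(a)\tr(b),\qquad a\in\cA,\ b\in\cB .
\end{equation}
Every derivation of $\cA$ is inner, and every $Y\in\fh$ is traceless. So $Y$ has a unique decomposition $Y=Y'+Y''$ with $Y'\in\cA$ and $Y''\in\cB$ both traceless. By uniqueness, $Y\mapsto Y'$ and $Y\mapsto Y''$ are homomorphisms of Lie algebras. As $\fh$ is simple, each is zero or injective.

If the first is zero, then $\cA$ commutes with $\fh$, and $\cA=\R$. If the second is zero, then $\cB$ commutes with $\fh$, so $\cB=\R$ and $\cA=\End(\fn)$. Suppose that both are injective. Let $(X_i)$ and $(Y_i)$ be bases of $\fh$ that are dual for the Killing form, and put
\[
\Omega=\sum_iX_i'\,Y_i'' .
\]
The tensor $\sum_iX_i\otimes Y_i$ is nonzero and $\fh$-invariant. Hence $\Omega$ is nonzero and commutes with $\fh$, so it is a nonzero scalar. But $\tr\Omega=0$ by \eqref{trace}, a contradiction.
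\end{proof}

\begin{proof}[Proof of Proposition \ref{scalar}]
Let $\cA$ be the set of $a\in\End(\fn)$ for which $x\mapsto (Dh_x)^{-1}a\,Dh_x$ agrees almost everywhere with a continuous map, denoted $x\mapsto\theta_x(a)$. It is a subalgebra containing the identity.

Since $h$ respects stable and unstable plaques, $Dh_x$ sends the Anosov splitting of $\alpha(\gamma_0)$ to $V^s\oplus V^u$ for almost every $x$. That splitting is continuous, so $\cA$ contains the projection onto $V^s$ along $V^u$. In particular $\cA\neq\R$.

For $a\in\cA$ and $\gamma\in\Gamma$, equation \eqref{cocycle} gives, almost everywhere,
\[
(Dh_x)^{-1}L(\gamma)^{-1}a\,L(\gamma)\,Dh_x=(D\alpha(\gamma)_x)^{-1}\,\theta_{\alpha(\gamma)x}(a)\,D\alpha(\gamma)_x .
\]
The right side is continuous in $x$. So $L(\Gamma)$ normalizes $\cA$, and hence so does its Zariski closure. By Lemma \ref{algebra}, $\cA=\End(\fn)$.

For almost every $x$, the map $\theta_x$ is a unital algebra endomorphism of $\End(\fn)$. By continuity this holds for every $x$. By the Skolem--Noether theorem, $\theta_x(a)=S_x^{-1}aS_x$, where the class of $S_x$ in $\mathrm{PGL}(\fn)$ is unique and depends continuously on $x$. The group $\{|\det S|=1\}$ is a double cover of $\mathrm{PGL}(\fn)$, so $S_x$ can be chosen locally continuously in it, and is then determined up to sign. Almost everywhere, $Dh_xS_x^{-1}$ commutes with $\End(\fn)$ and is therefore a scalar.
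\end{proof}

\subsection{Proof of Theorem \ref{B}}

The norm $v\mapsto|S_xv|$ does not depend on the sign of $S_x$. It defines a continuous Riemannian metric on $M$, which proves (1).

If $h$ is a $C^1$ diffeomorphism, then $\mu$ is a continuous invariant volume. Conversely, suppose that $\alpha(\gamma_0)$ preserves a continuous volume $\phi\,m$. This measure is absolutely continuous with respect to the ergodic probability $\mu$, so it equals $\mu$. Thus
\[
|\lambda|^d=|\det Dh|=\phi\quad\text{almost everywhere.}
\]
It follows that the weak derivatives of $h$ and $h^{-1}$ are bounded, and so $h$ is bi-Lipschitz. It remains to show that the sign of $\lambda$ is locally constant.

Fix $x_0\in M$. In coordinates near $x_0$ and $h(x_0)$, we have $Dh_x=\epsilon(x)B(x)$ almost everywhere, where $B$ is continuous and invertible and $\epsilon$ is measurable with values $\pm1$. Choose $c_0>0$, and then a small open cube about $x_0$, such that on the cube
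\begin{equation}\label{cube}
|h(x)-h(y)|\ge c_0|x-y|,\qquad\|B(x)-B(x_0)\|\le c_0/2 .
\end{equation}
Let $e$ be a coordinate vector. On almost every line $x+\R e$, for every segment in the cube,
\[
h(x+be)-h(x+ae)=\int_a^b\epsilon(x+te)B(x+te)e\,dt .
\]
Suppose that on such a line $\epsilon$ takes both values on sets of positive length. By the Lebesgue density theorem, its mean over $[a,b]$ is positive for some $a<b$ and negative for others. This mean is a continuous function on a connected set of pairs $(a,b)$, so it vanishes for some $a<b$. For that pair we may replace $B$ by $B-B(x_0)$ in the integral. This gives $|h(x+be)-h(x+ae)|\le c_0(b-a)/2$, which contradicts \eqref{cube}.

So $\epsilon$ is almost everywhere constant on almost every line in each coordinate direction. Its distributional derivatives therefore vanish, and it is almost everywhere constant on the cube. Hence the weak derivative of $h$ has a continuous invertible representative, and $h$ is a $C^1$ diffeomorphism. \qed

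\section{Actions that are not differentiably conjugate}\label{sec:examples}

Let $\rho$ and $Z$ be as in Theorem \ref{C}. Multiplying $Z$ by a constant if necessary, we assume that $e^Z$ is not the identity. Replacing $\Gamma$ by its image, we assume that $\rho$ is faithful. Let $\Sigma$ be the finite symmetric generating set, and let $|\gamma|$ denote word length.

By \eqref{chart}, an affine map that is the identity on an open set is the identity. By Baire's theorem, some point $x_0\in M$ has trivial stabilizer. We use the chart $\iota(u)=\exp(u)x_0$.

\subsection{Diffeomorphisms that almost commute with the action}

\begin{proposition}\label{almost}
For every $\varepsilon>0$ there is a smooth diffeomorphism $\Phi$ of $M$ such that:
\begin{enumerate}[(1)]
\item $\Phi$ and $\Phi^{-1}$ are uniformly $\varepsilon$-close to the identity.
\item $d_{C^1}(\Phi\rho(s)\Phi^{-1},\rho(s))<\varepsilon$ for every $s\in\Sigma$.
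\item $\Phi(\iota(u))=\iota(e^Zu)$ for all $u$ near $0$.
\item If $\tr Z=0$, then $\Phi$ preserves $m$.
\end{enumerate}
\end{proposition}

We first cut off the linear vector field $Z$ on a logarithmic scale.

\begin{lemma}\label{field}
For all $r,\zeta>0$ there is a smooth vector field $X$ on $\fn$, compactly supported in $B(0,r)$, such that $X(u)=Zu$ near $0$, and $DX$ is everywhere within $\zeta$ of the segment $\{tZ:0\le t\le1\}$. If $\tr Z=0$, then $X$ is divergence free.
\end{lemma}

\begin{proof}
Fix a smooth function $\chi_0:\R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For $0<\tau<1$ put $\chi(u)=\chi_0(\tau\log(|u|/r))$, with $\chi(0)=1$. Then $|u||D\chi|+|u|^2|D^2\chi|\le C\tau$. Define
\[
X(u)=\chi(u)Zu+\frac1d\Big(D\chi_u(u)\,Zu-D\chi_u(Zu)\,u\Big).
\]
We have $DX=\chi Z+O(\tau)$ uniformly, so the first assertion holds for small $\tau$. If $\tr Z=0$, direct differentiation shows that
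\[
X_i=\frac1d\sum_j\partial_j\Big(\chi\cdot\big(u_j(Zu)_i-u_i(Zu)_j\big)\Big).
\]
The expression being differentiated is antisymmetric in $i$ and $j$, so $\sum_i\partial_iX_i=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{almost}]
Let $K$ be the supremum in \eqref{bounded}, and let $n$ be a large integer. Choose $r$ so small that $\|L(\gamma)\|r\le1/n$ for $|\gamma|\le n$, and that the sets $\rho(\gamma)\iota(B(0,r))$ with $|\gamma|\le n$ are pairwise disjoint embedded balls. Then take $X$ from Lemma \ref{field}, with $\zeta$ so small that
\begin{equation}\label{uniform}
\|L(\gamma)\,DX_u\,L(\gamma)^{-1}\|\le K+1,\qquad\forall u\in\fn,\ |\gamma|\le n .
\end{equation}
Let $X_\gamma$ be the image of $X$ under $\rho(\gamma)\circ\iota$, extended by zero. By \eqref{chart}, in the exponential chart at $\rho(\gamma)x_0$ it is the field $u\mapsto L(\gamma)X(L(\gamma)^{-1}u)$. This field vanishes at $0$. So \eqref{uniform} gives $\|X_\gamma\|_{C^1}\le C$ for $|\gamma|\le n$, with $C$ independent of $n$.

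Put $a(\gamma)=\max\{0,1-|\gamma|/n\}$, and let $\Phi$ be the time one map of $\sum_\gamma a(\gamma)X_\gamma$. Properties (3) and (4) follow from Lemma \ref{field}. Property (1) holds for large $n$, since the disjoint balls supporting the fields have diameter $O(1/n)$.

For $s\in\Sigma$, the map $\rho(s)^{-1}\Phi\rho(s)$ is the time one map of $\sum_\gamma a(s\gamma)X_\gamma$. Both sums involve only elements with $|\gamma|\le n$. The corresponding fields have disjoint supports, so the two flows commute. Therefore $\rho(s)^{-1}\Phi\rho(s)\Phi^{-1}$ is the time one map of
\[
\sum_{|\gamma|\le n}\big(a(s\gamma)-a(\gamma)\big)X_\gamma .
\]
This field has $C^1$ norm $O(1/n)$, which gives (2) for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

We choose diffeomorphisms $\Phi_j$ successively by Proposition \ref{almost}, and put
\[
\Psi_0=\mathrm{id},\qquad\Psi_j=\Phi_1\circ\cdots\circ\Phi_j,\qquad\alpha_j=\Psi_j\,\rho\,\Psi_j^{-1}.
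\]
Once $\Psi_{j-1}$ is fixed, conjugation by it is continuous in the $C^1$ topology. So for any $\delta_j>0$ we can choose $\Phi_j$ such that
\[
d_{C^0}(\Psi_j^{\pm1},\Psi_{j-1}^{\pm1})<\delta_j,\qquad d_{C^1}(\alpha_j(s),\alpha_{j-1}(s))<\delta_j\quad\forall s\in\Sigma .
\]
After choosing $\Phi_j$, take $r_j>0$ such that $(1+\|e^{jZ}\|)r_j\le1/j$ and $\Psi_j(\iota(u))=\iota(e^{jZ}u)$ for $|u|\le r_j$. Given $\delta>0$, we require
\[
\delta_i\le2^{-i}\delta,\qquad\delta_i\le2^{-i}r_j\quad\forall j<i .
\]

Then $\Psi_j$ and $\Psi_j^{-1}$ converge uniformly to a homeomorphism $\Psi$ and its inverse, and $\Psi(x_0)=x_0$. For $s\in\Sigma$, the maps $\alpha_j(s)$ converge in the $C^1$ topology to $\Psi\rho(s)\Psi^{-1}$. As $\Sigma$ is symmetric, $\alpha=\Psi\rho\Psi^{-1}$ is an action by $C^1$ diffeomorphisms. It is within $\delta$ of $\rho$, and so it is Anosov if $\delta$ is small. If $\tr Z=0$, every $\alpha_j$ preserves $m$, and so does $\alpha$. This proves (2).

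We have $d_{C^0}(\Psi,\Psi_j)\le2^{-j}r_j$. Reading $\Psi$ in the chart $\iota$, we get
\begin{equation}\label{blowup}
\sup_{|u|=1}\big|r_j^{-1}\Psi(r_ju)-e^{jZ}u\big|\longrightarrow0 .
\end{equation}
If $\Psi$ were a $C^1$ diffeomorphism, then $e^{jZ}$ would converge to the invertible matrix $D\Psi_{x_0}$. This would force $e^Z$ to be the identity, which we excluded. If $Z$ is the identity, \eqref{blowup} shows that $\Psi$ is not Lipschitz.

Finally, suppose that a homeomorphism $k$ conjugates $\alpha$ to an affine action $\rho'$. Then $k\circ\Psi$ conjugates $\rho$ to $\rho'$. If $\rho(\gamma_0)$ is Anosov, then $\rho'(\gamma_0)$ is expansive, so both have hyperbolic linear parts by Subsection \ref{translates}. By Theorem \ref{walters}, $k\circ\Psi$ is affine. Hence $k$ is not a $C^1$ diffeomorphism, and it is not bi-Lipschitz when $Z$ is the identity. This proves (1) and (3). \qed

\subsection{Proof of Corollary \ref{CB}}

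The representation $\pi$ is nontrivial, because $L(\Gamma)$ is unbounded. Clearly (1) implies (2).

Assume (3). Then $c$ in \eqref{super} takes scalar values, hence values in $\{\pm1\}$. By the Borel density theorem, the Lie algebra of the Zariski closure of $L(\Gamma)$ is that of $\pi(G)$. It is simple and acts absolutely irreducibly. So Theorem \ref{B} gives (1).

Assume that (3) fails. As $\pi$ is completely reducible, its commutant has real dimension at least $2$, and so contains a nonzero traceless element $Z$. On the finite index subgroup where \eqref{super} holds,
\[
L(\gamma)ZL(\gamma)^{-1}=c(\gamma)Zc(\gamma)^{-1},
\]
which is bounded. So \eqref{bounded} holds. The lattice $\Gamma$ is finitely generated, and Theorem \ref{C} shows that (2) fails.

For the last assertion, Corollary \ref{CA} provides an affine model. A nontrivial representation of $\SL(d,\R)$ of dimension $d$ is the standard one or its dual, so (3) holds. \qed

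\end{document}
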